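# Local Shimura varieties are Stein and satisfy the $C_{\rm st}$ conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Hansen and Scholze that local Shimura varieties are Stein spaces. There is no restriction on the local Shimura datum, the level or the prime. Consequently the $C_{\rm st}$ conjecture of Colmez and Nizioł, recently shown to fail for general analytic varieties, holds for every local Shimura variety. It also follows that their compactly supported $\ell$-adic cohomology vanishes below the middle degree. The proof is local, and rests on a Stein criterion that can be checked on a pro-finite-étale cover.

## 1. Introduction

### 1.1. Background

Let $X$ be a smooth partially proper rigid analytic variety over a $p$-adic field with completed algebraic closure $C$. Colmez and Nizioł conjectured [CN1, Conj. 1.4] that for $r\ge i$ there is an exact sequence

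$$
\begin{aligned}
0\to H^i_{\text{proét}}(X_C,\mathbf Q_p(r))&\to (H^i_{\rm HK}(X_C)\widehat\otimes B^+_{\rm st})^{N=0,\varphi=p^r}\oplus H^i\big(F^r(R\Gamma_{\rm dR}(X)\widehat\otimes B^+_{\rm dR})\big)\\
&\to H^i_{\rm dR}(X)\widehat\otimes B^+_{\rm dR}\to0 .
\end{aligned}\tag{1}
$$

A companion statement [CN1, Conj. 1.6] recovers de Rham and Hyodo–Kato cohomology from pro-étale cohomology. They proved both for several classes of varieties, including proper and Stein varieties. A main motivation for the theory is the $p$-adic local Langlands correspondence [CN2, §1.3], where the relevant spaces are local Shimura varieties.

Colmez, Nizioł and Shao [CNS] have shown that (1) fails in general, already for a family of elliptic curves over a disc with non-constant period map. They also show that its validity does not pass to open subspaces. Whether it holds for local Shimura varieties therefore depends on their global geometry.

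We call a rigid space *Stein* if it is partially proper and has an admissible cover by affinoids $U_0\subset U_1\subset\cdots$ such that each map $\mathcal O(U_{n+1})\to\mathcal O(U_n)$ has dense image. This is Kiehl's notion: after passing to a subsequence, each $U_n$ is a relatively compact Weierstrass domain in the next (see [MP, Rem. 1.2]).

**Conjecture** (Hansen–Scholze [Ha, Conj. 1.10]). *Local Shimura varieties are Stein.*

The known cases listed in [Ha, §1.3] are the Lubin–Tate and Drinfeld towers, the $\mu$-ordinary data, and some Hodge–Newton reducible cases built from these. Recently Yang [Y] proved the conjecture for the basic datum with $G=\mathrm{GL}_n$, $n$ odd, and $\mu=(1,1,0,\dots,0)$. This includes Hansen's test case $n=5$. To my knowledge these are the best previous results, and the conjecture was open even for $\mathrm{GL}_n$.

### 1.2. Results

Let $(G,b,\mu)$ be a local Shimura datum in the sense of [SW2, Def. 24.1.1]. Thus $G$ is any connected reductive group over $\mathbf Q_p$, $\mu$ is a conjugacy class of minuscule cocharacters with reflex field $E$, and $b$ need not be basic. For a compact open subgroup $K\subset G(\mathbf Q_p)$, let $\mathcal M_K$ be the associated local Shimura variety over $\breve E$. Let $d$ be its dimension.

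**Theorem A.** *For every prime $p$, every local Shimura datum $(G,b,\mu)$ and every $K$, the rigid space $\mathcal M_K$ is Stein.*

**Corollary B.** *Let $X=\mathcal M_K$ be any local Shimura variety.*

1. *Every coherent sheaf on $X$ has vanishing higher cohomology.*
2. *Both directions of the $C_{\rm st}$ conjecture* [CN1, Conj. 1.4 and 1.6] *hold for $X$. For $r\ge0$ there is an exact sequence*
$$0\to\Omega^{r-1}(X_C)/\ker{\rm d}\to H^r_{\text{proét}}(X_C,\mathbf Q_p(r))\to(H^r_{\rm HK}(X_C)\widehat\otimes B_{\rm st}^+)^{N=0,\varphi=p^r}\to0,$$
*and $H^r_{\text{proét}}(X_C,\mathbf Q_p)=0$ for $r>d$.*
3. *Let $\ell\ne p$. Then $H^i_c(X_C,\mathbf Z/\ell^n)$ and $H^i_c(X_C,\mathbf Z_\ell)$ vanish for $i<d$, and $H^d_c(X_C,\mathbf Z_\ell)$ is torsion-free.*

Theorem A follows from a general Stein criterion, Theorem 3.1. The proof uses no $p$-divisible groups and no global Shimura varieties. It does not require the infinite-level space to be perfectoid.

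### 1.3. The method

Let $U\subset\mathcal M_K$ be a quasi-compact open subset and $\omega$ its canonical bundle. The de Rham period map is étale, so a power of $\omega^{-1}$ extends to an ample bundle on a formal model of $U$. At infinite level, the Hodge–Tate periods generate $\omega$. We deduce that a power of $\omega$ has a model that is globally generated modulo $p$. A tensor product of the two is an *ample bundle on a formal model whose generic fibre is trivial*.

Next we evaluate the universal modification at many points of the Fargues–Fontaine curve. This embeds the infinite-level space as a closed subspace of a product of affine spaces over *different* untilts of $C^\flat$. The coordinates are not analytic functions, but modulo $p$ the untilts agree. This is enough to show that their sublevel sets have formal models whose special fibres are proper over affine schemes. Serre vanishing for the ample bundle then shows that the sublevel sets are affinoid, with dense restriction maps.

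Several ingredients have precedents. Comparing two opposite kinds of positivity on one line bundle is how Griffiths and Schmid [GS] exhaust complex period domains. Yang [Y] builds functions by multiplying period coordinates with sections of a Hodge bundle coming from a global moduli space. Approximating Hodge–Tate periods at finite level is the idea behind Scholze's substitutes for Hasse invariants [S2]. Embedding infinite-level spaces in Banach–Colmez spaces goes back to Scholze and Weinstein [SW1].

## 2. Formal models

In §§2–3, $F$ is a complete discretely valued extension of $\mathbf Q_p$ with completed algebraic closure $C$. Rigid spaces over $F$ are viewed as adic spaces.

A *point* of a rigid space $X$ means a morphism $x:\operatorname{Spa}(\Omega,\mathcal O_\Omega)\to X$, where $\Omega/F$ is complete and algebraically closed. Two quasi-compact opens with the same points are equal. A function on a quasi-compact rigid space is power-bounded if and only if $|f(x)|\le1$ at every point.

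A partially proper space $X$ is separated. Each of its points extends uniquely to $\operatorname{Spa}(\Omega,\Omega^+)\to X$, for every open valuation subring $\Omega^+$ with $\mathcal O_F\subset\Omega^+\subset\mathcal O_\Omega$.

Let $U$ be a quasi-compact separated rigid space. A *model* of $U$ is a flat $p$-adic formal scheme $\mathfrak U$ of finite type over $\mathcal O_F$ with generic fibre $U$. The subscript $0$ denotes reduction modulo $p$, and $\eta$ denotes the generic fibre. Thus $\mathfrak U_0$ is a separated noetherian scheme. We use three standard facts.

* **(R1)** Any two models are dominated by an admissible blow-up of the first. Given finitely many quasi-compact opens of $U$ and finitely many power-bounded functions on them, there is a model in which these opens come from open formal subschemes to which the functions extend [BL1, §4].
* **(R2)** Let $U\to U'$ be a flat morphism of quasi-compact separated rigid spaces, and let $\mathfrak U'$ be a model of $U'$. Then the morphism extends to a flat morphism from a model of $U$ to an admissible blow-up of $\mathfrak U'$ [BL2, Thm. 5.2].
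* **(R3)** Every morphism $\operatorname{Spa}(\Omega,\Omega^+)\to U$ extends to $\operatorname{Spf}\Omega^+\to\mathfrak U$ [Hu, §1.9]. Every point of the scheme $\mathfrak U_0$ is the specialization of a point of $U$ [Be, Prop. 2.4.4].

**Lemma 2.1.** *Let $Y$ be a smooth projective $F$-variety of pure dimension, $A$ an ample line bundle on $Y$, and $g:U\to Y^{\rm an}$ étale. Every model of $U$ is dominated by a model carrying a line bundle $\mathfrak A$ such that $\mathfrak A_0$ is ample and $\mathfrak A_\eta$ is a positive power of $g^*A$.*

*Proof.* Call such a bundle *positive*, and use the same word for models of $Y^{\rm an}$. If a model has a positive bundle $\mathfrak A$, so does each admissible blow-up. Indeed, the inverse image $\mathfrak J$ of the blown-up ideal is relatively ample and has trivial generic fibre, so $\mathfrak A^n\otimes\mathfrak J$ is positive for $n\gg0$. By (R1), it suffices to find one model of $U$ with a positive bundle.

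Embed $Y$ in projective space by a power of $A$. The completion of its closure over $\mathcal O_F$ has a positive bundle. By (R2), $g$ extends to a flat morphism $\mathfrak U\to\mathfrak Y$, where $\mathfrak Y$ has a positive bundle. The schemes $\mathfrak U_0$ and $\mathfrak Y_0$ have the same pure dimension, so the flat map $\mathfrak U_0\to\mathfrak Y_0$ is quasi-finite. It is separated, hence quasi-affine by Zariski's main theorem. It therefore pulls ample bundles back to ample bundles. ∎

**Lemma 2.2.** *Let $\mathfrak N$ be a line bundle on a model $\mathfrak U$ with $H^1(\mathfrak U_0,\mathfrak N_0)=0$. Then $H^1(\mathfrak U,\mathfrak N)=0$, and $H^0(\mathfrak U,\mathfrak N)\to H^0(\mathfrak U_0,\mathfrak N_0)$ is surjective.*

*Proof.* The Čech complex of a finite affine cover has $p$-adically complete, torsion-free terms. By hypothesis, each $1$-cocycle can be written $\partial y+pz$, and $z$ is again a cocycle. Iterating and summing shows that it is a coboundary. The second claim follows from the exact sequence $0\to\mathfrak N\xrightarrow{p}\mathfrak N\to\mathfrak N_0\to0$. ∎

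**Proposition 2.3.** *Let $\mathfrak U$ be a model of $U$. Assume that*

* *(a) there is a proper morphism $(\bar c_1,\dots,\bar c_N):\mathfrak U_0\to\mathbf A^N_{\mathcal O_F/p}$;*
* *(b) there is a line bundle $\mathfrak L$ on $\mathfrak U$ with $\mathfrak L_0$ ample and $\mathfrak L_\eta$ trivial.*

*Then the following hold.*

1. *$U$ is affinoid.*
2. *Let $\mathfrak I$ be a line bundle on $\mathfrak U$ with $\mathfrak I_0$ globally generated, and let $\sigma\in H^0(\mathfrak U,\mathfrak I)$ have no zero on $U$. Let $\mathfrak U'\subset\mathfrak U$ be the open subset where $\sigma$ generates $\mathfrak I$, and let $U'=\mathfrak U'_\eta$. Then $\mathcal O(U)\to\mathcal O(U')$ has dense image.*

*Proof.* Put $B=\mathcal O_F\langle T_1,\dots,T_N\rangle$, so that $\mathfrak U_0$ is proper over the noetherian ring $B_0$.

(1) By Serre vanishing, we may replace $\mathfrak L$ by a power and assume $H^1(\mathfrak U_0,\mathfrak L_0)=0$. Then $H^1(\mathfrak U,\mathfrak L)=0$ by Lemma 2.2. Clearing denominators in a trivialization of $\mathfrak L_\eta$ and in its inverse gives maps
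$$\mathcal O_{\mathfrak U}\to\mathfrak L\to\mathcal O_{\mathfrak U}\tag{2}$$
whose composite is $p^r$ for some $r\geq 0$. Hence $p^r$ kills $H^1(\mathfrak U,\mathcal O)$.

We claim that $\bar c^{\,p^r}$ lifts to $\mathfrak U$ for every $\bar c\in\mathcal O(\mathfrak U_0)$. Choose lifts $c_a$ of $\bar c$ on the members of a finite affine cover. Since $c_a\equiv c_{a'}\bmod p$, we have
$$c_a^{p^r}-c_{a'}^{p^r}=p^{r+1}z_{aa'}$$
for a cocycle $z$. Write $p^rz_{aa'}=y_a-y_{a'}$. The functions $c_a^{p^r}-py_a$ glue to the required lift.

Lifts of the $\bar c_k^{\,p^r}$ define a morphism $\mathfrak U\to\operatorname{Spf}B$. It is proper, because raising the coordinates of $\mathbf A^N$ to a power is a finite map. By Grothendieck's existence theorem [EGA III, 5.1.4 and 5.4.5], $\mathfrak U$ is the completion of a projective $B$-scheme $\mathcal U$, the bundle $\mathfrak L$ comes from an ample bundle on $\mathcal U$, and the maps (2) are algebraic. So the structure sheaf of $\mathcal U[1/p]$ is ample. Thus $\mathcal U[1/p]$ is quasi-affine and proper over $B[1/p]$, hence finite.

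Since $\mathcal U$ is proper over $B$, the space $U$ is the analytification of $\mathcal U[1/p]$ over the closed polydisc. It is finite over the polydisc, and therefore affinoid.

(2) Generating sections of $\mathfrak I_0$ give a proper map $h:\mathfrak U_0\to\mathbf P^m_{B_0}$ with $h^*\mathcal O(1)=\mathfrak I_0$. Replace $\mathfrak L$ by a power such that $R^ih_*\mathfrak L_0=0$ for $i>0$. For $j\gg0$ we then have
$$H^1(\mathfrak U_0,\mathfrak L_0\otimes\mathfrak I_0^j)=H^1\big(\mathbf P^m_{B_0},(h_*\mathfrak L_0)(j)\big)=0.$$

Let $s\in H^0(\mathfrak U',\mathfrak L)$. For $j\gg0$, the reduction of $s\sigma^j$ extends from $\mathfrak U'_0$ to $\mathfrak U_0$. By Lemma 2.2, the extension lifts to some $s_1\in H^0(\mathfrak U,\mathfrak L\otimes\mathfrak I^j)$. Then $s_1\sigma^{-j}$ is a section of $\mathfrak L_\eta$ on all of $U$, and
$$s-s_1\sigma^{-j}\in pH^0(\mathfrak U',\mathfrak L).$$
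By iteration, $s$ is a limit of restrictions of sections on $U$. Since $H^0(U',\mathfrak L_\eta)=H^0(\mathfrak U',\mathfrak L)[1/p]$ and $\mathfrak L_\eta$ is trivial, the claim follows. ∎

## 3. A Stein criterion

### 3.1. Functions on other untilts

Fix $p^\flat\in C^\flat$ with $(p^\flat)^\sharp=p$. For $u\in\overline{\mathbf F}_p^\times\subset C^\flat$, put
$$\xi_u=p-[up^\flat].$$
This element is primitive of degree one. For an affinoid perfectoid $\operatorname{Spa}(R,R^+)$ over $C$, it defines an untilt of $R^\flat$:
$$R_u^+=W(R^{\flat+})/\xi_u,\qquad R_u=R_u^+[1/p].$$
We have $R_1=R$, and there are functorial isomorphisms
$$R_u^+/p=R^{\flat+}/p^\flat=R^+/p.\tag{3}$$
For $f\in R_u^+$, write $\bar f$ for its class in $R^+/p$.

If $R=\Omega$ is an algebraically closed field, so is $\Omega_u$. We normalize $|p|=1/p$ in both. Then (3) preserves absolute values greater than $|p|$. Moreover, $f\in\mathcal O_{\Omega_u}$ lies in $\Omega_u^+$ if and only if $\bar f\in\Omega^+/p\mathcal O_\Omega$.

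A *$u$-function* on a diamond $Z$ over $\operatorname{Spd}C$ is a functorial assignment of an element of $R_u$ to each $\operatorname{Spa}(R,R^+)\to Z$. Equivalently, it is a map $Z\to(\mathbf A^1_{C_u})^\diamond$ over $\operatorname{Spd}C=\operatorname{Spd}C_u$.

### 3.2. Statement

Let $X$ be a rigid space over $F$ and $\Gamma$ a profinite group. Let
$$\widetilde X=\varprojlim X_{\Gamma'}\to X$$
be a pro-finite-étale $\Gamma$-torsor, viewed as a diamond, where $\Gamma'$ runs over the open normal subgroups. We have $|\widetilde X|=\varprojlim|X_{\Gamma'}|$ [S3, Lemmas 11.22 and 15.6]. Assume given a map $\widetilde X\to\operatorname{Spd}C$ over $\operatorname{Spd}F$.

A *section over $\widetilde X$* of a line bundle on $X$ means a section of its pullback as a module over the completed structure sheaf.

**Theorem 3.1.** *Suppose that $X$ is partially proper and that the following two conditions hold.*

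* **(P)** *Positivity. There are a smooth projective $F$-variety $Y$ of pure dimension, an ample line bundle $A$ on $Y$, and an étale map $g:X\to Y^{\rm an}$, such that $L=g^*A^{-1}$ has finitely many sections over $\widetilde X$ with no common zero.*
* **(C)** *Convexity. There are $u_j$-functions $f_j$ on $\widetilde X$, for $1\le j\le m$, such that the open set $\{|f_1|\le\rho,\dots,|f_m|\le\rho\}\subset|\widetilde X|$ is quasi-compact for every $\rho\in p^{\mathbf Q}$.*

*Then $X$ is Stein.*

No equivariance is required of the sections or the functions. Neither condition can be dropped: with $\widetilde X=X_C$, the space $\mathbf P^1$ satisfies (C), and $\mathbf A^2\setminus\{0\}$ satisfies (P).

For the rest of §3 we assume the hypotheses of the theorem. In particular, $X$ is smooth.

### 3.3. Descent by characteristic polynomials

Let $U\subset X$ be a quasi-compact open subset with preimage $\widetilde U\subset\widetilde X$, and let $M$ be a line bundle on $U$.

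A *multisection* of $M$ consists of a finite cover of $U$ by quasi-compact opens $V_a$, together with polynomials of a common degree $N\ge1$,
$$\Phi_a(T)=T^N+c_{a,1}T^{N-1}+\dots+c_{a,N},\qquad c_{a,k}\in M^k(V_a).$$
At an $\Omega$-valued point $x$ of $V_a$, the polynomial $\Phi_a$ has $N$ roots in the $\Omega$-line $M_x$, counted with multiplicity.

Call the multisection *consistent* if at every point $x$:

* the roots generate a nonzero $\mathcal O_\Omega$-submodule $\Lambda_x\subset M_x$ that does not depend on $a$;
* the multiset of their classes in $\Lambda_x/p^{1/2}\Lambda_x$ does not depend on $a$.

**Lemma 3.2.**

1. *Let $h_j$ be $u_j$-functions on $\widetilde U$ with $|h_j|\le1$ on $|\widetilde U|$, for $1\le j\le m$. There is a multisection of $\mathcal O_U$ with the following properties at every point $x$. The roots lie in $\mathcal O_\Omega$. The multiset of their classes in $\mathcal O_\Omega/p$ does not depend on $a$. Its underlying set is*
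$$\{\bar h_j(\tilde x):1\le j\le m,\ \tilde x\text{ a lift of }x\text{ to }\widetilde X\}.$$
2. *The bundle $L|_U$ has a consistent multisection.*

*Proof.* Cover $U$ by finitely many affinoids $V_a$ on which $L$ is trivial and which have toric charts, that is, maps to a torus that are composites of rational embeddings and finite étale maps. Extend scalars to finite extensions of $F$ and extract $p$-power roots of the coordinates. This gives a tower of finite étale covers $V_a^\lambda\to V_a$, each of constant degree. By [S1, Ex. 4.4, Lemmas 4.5 and 4.6],
$$Z_a=\varprojlim_{\lambda,\Gamma'}V_a^\lambda\times_XX_{\Gamma'}=\operatorname{Spa}(R_a,R_a^+)$$
is affinoid perfectoid, and $R_a^+$ is the $p$-adic completion of the union of the rings of power-bounded functions at finite level. We view $Z_a$ over $C$ through its map to $\widetilde X$.

*Approximation in case (1).* By (3), $h_j$ gives a class in $R_a^+/p$. Choose a power-bounded function $s_{a,j}$ at finite level representing it. For a point $x$ with lift $\tilde x$, put
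$$E_x=p\mathcal O_\Omega,\qquad \beta_j(\tilde x)=\bar h_j(\tilde x)\in\mathcal O_\Omega/E_x.$$

*Approximation in case (2).* Let $s_j$ be the sections given by (P), and trivialize $L$ on $V_a$. By compactness there is an integer $r$ such that $\max_j|s_j|\ge|p|^r$ at every point of $Z_a$. Choose sections $s_{a,j}$ at finite level with $s_{a,j}-s_j\in p^{r+1}R_a^+$.

Let $\Lambda_x\subset L_x$ be the $\mathcal O_\Omega$-module generated by the $s_j(\tilde x)$, for all $j$ and all lifts $\tilde x$. At any point $z$ of $Z_a$, the $s_{a,j}(z)$ generate the same module as the $s_j(z)$. Hence $\Lambda_x$ is also generated by the $s_{a,j}(z)$ with $z$ above $x$. Put
$$E_x=p\Lambda_x,\qquad\beta_j(\tilde x)=s_j(\tilde x)\bmod E_x.$$

*The polynomials.* In both cases, $E_x$ and $\beta_j(\tilde x)$ do not depend on $a$, and
$$s_{a,j}(z)\bmod E_x=\beta_j(\tilde x)\quad\text{for every point $z$ of $Z_a$ above $\tilde x$.}\tag{4}$$
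Choose one $\Gamma'$, and indices $\lambda_a$, such that every $s_{a,j}$ is defined on $Z_a'=V_a^{\lambda_a}\times_XX_{\Gamma'}$. Let $\delta_a$ be the degree of $V_a^{\lambda_a}\to V_a$, and let $\delta=\prod_a\delta_a$. Set
$$\Phi_a(T)=\prod_j\operatorname{Nm}_{Z'_a/V_a}(T-s_{a,j})^{\delta/\delta_a}.$$
These polynomials have the same degree.

A point of $Z_a'$ above $x$ is a pair $(v,x')$, with $v$ in $V_a^{\lambda_a}$ and $x'$ in $X_{\Gamma'}$. For any lift $\tilde x$ of $x'$, there is a point of $Z_a$ above both $v$ and $\tilde x$. So (4) shows that $\beta_j(\tilde x)$ depends only on $j$ and $x'$, and that it is the class of $s_{a,j}(v,x')$ for every $v$. Write $\beta_j(x')$ for it.

Modulo $E_x$, the roots of $\Phi_a$ at $x$ are therefore the $\beta_j(x')$, with each pair $(j,x')$ counted $\delta$ times. This multiset does not depend on $a$, and both assertions follow. ∎

**Lemma 3.3.** *Given a consistent multisection of $M$, there are an even integer $e>0$, a model $\mathfrak U$ of $U$, and a line bundle $\mathfrak N$ on $\mathfrak U$ with the following properties: $\mathfrak N_\eta=M^e$; the bundle $\mathfrak N_0$ is globally generated; and $x^*\mathfrak N=\Lambda_x^{e}$ inside $M_x^e$ at every point $x$.*

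*Proof.* At a point $x$ of $V_a$ we have $c_{a,k}(x)\in\Lambda_x^k$. At least one $c_{a,k}(x)$ generates $\Lambda_x^k$. Otherwise, in a basis of $\Lambda_x$, the polynomial would reduce to $T^N$ over the residue field, and no root would generate $\Lambda_x$. Consistency also gives
$$c_{a,k}(x)\equiv c_{a',k}(x)\pmod{p^{1/2}\Lambda_x^k}.$$

Put $e=2p\cdot N!$ and $t_{a,k}=c_{a,k}^{e/k}\in M^e(V_a)$. In $\mathcal O_\Omega$, the congruence $y\equiv y'\bmod p^{1/2}$ implies $y^p\equiv y'^p\bmod p$. Thus the $t_{a,k}(x)$ generate $\Lambda_x^e$, and
$$t_{a,k}(x)\equiv t_{a',k}(x)\pmod{p\Lambda_x^e}.$$

Subdivide each $V_a$ according to which $t_{a,k}$ is largest. We may then assume that one of them, called $t_a$, generates $\Lambda_x^e$ at every point of $V_a$. The functions
$$\frac{t_{a,k}}{t_a}\ \text{ on }V_a,\qquad \frac{t_{a'}}{t_a}\ \text{ and }\ \frac{t_{a,k}-t_{a',k}}{p\,t_a}\ \text{ on }V_a\cap V_{a'}$$
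are power-bounded. By (R1), choose a model in which the $V_a$ come from opens $\mathfrak V_a$ and all these functions extend. The modules $\mathcal O_{\mathfrak V_a}t_a$ glue to a line bundle $\mathfrak N$. For each $k$, the $t_{a,k}$ glue modulo $p$ to a global section of $\mathfrak N_0$. These sections generate $\mathfrak N_0$. ∎

### 3.4. Proof of Theorem 3.1

**Step 1: the exhaustion.** Choose $\varpi_j\in C_{u_j}$ with $\varpi_j^2=p$. For $n\ge0$, let
$$\Sigma_n=\{|\varpi_j^nf_j|\le1\text{ for all }j\}\subset|\widetilde X|.$$
By (C) this is a quasi-compact open set. It is therefore the preimage of a quasi-compact open subset of some $X_{\Gamma'}$, and it has finitely many $\Gamma$-translates. Their intersection is the preimage of a quasi-compact open subset $U_n\subset X$.

Finite étale covers of $\operatorname{Spa}(\Omega,\Omega^+)$ split. Hence, for a point $x$ of $X$ with extension $x^+:\operatorname{Spa}(\Omega,\Omega^+)\to X$, the lifts of $x^+$ to $\widetilde X$ correspond bijectively to those of $x$, and they form one $\Gamma$-orbit. It follows that
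$$x^+\text{ factors through }U_n\iff\varpi_j^nf_j(\tilde x)\in\Omega_{u_j}^+\ \text{ for all $j$ and all lifts $\tilde x$ of $x$.}\tag{5}$$

The $U_n$ increase. The preimage of any quasi-compact open subset of $X$ is quasi-compact and $\Gamma$-stable, so it lies in all translates of some $\Sigma_n$. Thus the $U_n$ form an admissible cover of $X$.

Fix $n\ge1$ and put $U=U_n$. It remains to show that $U$ is affinoid and that $\mathcal O(U)\to\mathcal O(U_{n-1})$ has dense image. We construct the data of Proposition 2.3.

**Step 2: a proper map.** Apply Lemma 3.2(1) to $h_j=\varpi_j^nf_j$. Let $\Phi_a$ be the resulting polynomials, with coefficients $c_{a,k}$. The functions $c_{a,k}$ and $(c_{a,k}-c_{a',k})/p$ are power-bounded. By (R1) there is a model $\mathfrak U$ on which the $c_{a,k}$ glue modulo $p$ to functions $\bar c_k\in\mathcal O(\mathfrak U_0)$. We claim that
$$(\bar c_1,\dots,\bar c_N):\mathfrak U_0\to\mathbf A^N_{\mathcal O_F/p}$$
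is proper. It is separated and of finite type, so we check the existence part of the valuative criterion.

Let $z\in\mathfrak U_0$. Let $D\subset\kappa(z)$ be a valuation ring containing the residue field of $F$ and all the $\bar c_k(z)$. By (R3), choose an $\Omega$-valued point $x$ of $U$ specializing to $z$. Extend $D$ to a valuation ring $D'$ of the residue field of $\Omega$, and let $\Omega^+\subset\mathcal O_\Omega$ be the preimage of $D'$. Since $X$ is partially proper, $x$ extends to $x^+:\operatorname{Spa}(\Omega,\Omega^+)\to X$.

For every lift $\tilde x$, the residue class of $\bar h_j(\tilde x)$ is a root of the monic polynomial
$$T^N+\bar c_1(z)T^{N-1}+\dots+\bar c_N(z)\in D[T].$$
It therefore lies in $D'$, which means that $h_j(\tilde x)\in\Omega^+_{u_j}$. By (5), $x^+$ factors through $U$. By (R3), it gives a map $\operatorname{Spec}D'\to\mathfrak U_0$ extending $z$. This map factors through $\operatorname{Spec}D$, because $D=D'\cap\kappa(z)$. The claim follows.

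**Step 3: the subset $U_{n-1}$.** Consider the multisection $(T^2-p)\Phi_a(T)$ of $\mathcal O_U$. Its roots at $x$ generate a module $\Lambda_x\supset p^{1/2}\mathcal O_\Omega$, and they are independent of $a$ modulo $p\mathcal O_\Omega\subset p^{1/2}\Lambda_x$. So it is consistent.

We have $\Lambda_x=p^{1/2}\mathcal O_\Omega$ if and only if $|h_j(\tilde x)|\le|p|^{1/2}$ for all $j$ and $\tilde x$. By (5), this holds if and only if $x$ is a point of $U_{n-1}$.

Lemma 3.3 gives an even integer $e$ and, on a finer model, a line bundle $\mathfrak I$ such that $\mathfrak I_\eta=\mathcal O_U$, $\mathfrak I_0$ is globally generated, and $x^*\mathfrak I=\Lambda_x^e$. The constant $\sigma=p^{e/2}$ lies in every $\Lambda_x^e$. After another use of (R1), it is a section of $\mathfrak I$. It has no zero on $U$, and it generates $x^*\mathfrak I$ exactly at the points of $U_{n-1}$. Hence the open formal subscheme where $\sigma$ generates $\mathfrak I$ has generic fibre $U_{n-1}$.

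**Step 4: an ample bundle with trivial generic fibre.** By Lemmas 3.2(2) and 3.3, a finer model carries a line bundle $\mathfrak N$ with $\mathfrak N_\eta=g^*A^{-e'}$ for some $e'>0$, and with $\mathfrak N_0$ globally generated.

All the properties obtained so far persist under pullback to a finer model. By Lemma 2.1, we may therefore also assume that $\mathfrak U$ carries a line bundle $\mathfrak A$ with $\mathfrak A_0$ ample and $\mathfrak A_\eta=g^*A^{e''}$ for some $e''>0$. Put
$$\mathfrak L=\mathfrak A^{e'}\otimes\mathfrak N^{e''}.$$
Its generic fibre is trivial. Its reduction is the tensor product of an ample bundle and a globally generated bundle, so it is ample.

Proposition 2.3 now shows that $U_n$ is affinoid and that $\mathcal O(U_n)\to\mathcal O(U_{n-1})$ has dense image. So $(U_n)_{n\ge1}$ is a Stein exhaustion of $X$. ∎

## 4. Local Shimura varieties

### 4.1. The moduli description

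Take $F=\breve E$ and $X=\mathcal M_K$. We recall the facts we need from [SW2, Lectures 19, 23 and 24] and [FS, §IX.3].

The space $X$ is smooth and partially proper. The diamond
$$\widetilde X=\Big(\varprojlim_{K'\subset K}\mathcal M_{K'}^\diamond\Big)\times_{\operatorname{Spd}F}\operatorname{Spd}C$$
is a pro-finite-étale torsor over $X$ under $\Gamma=K\times\operatorname{Gal}(\overline F/F)$.

Let $S=\operatorname{Spa}(R,R^+)$ be affinoid perfectoid over $C$. Write $\mathrm{FF}_S$ for the relative Fargues–Fontaine curve of $S^\flat$, and $\infty$ for the divisor defined by $\xi=\xi_1$. Let $\mathcal E_1$ be the trivial $G$-bundle and $\mathcal E_b$ the $G$-bundle attached to $b$. Both are canonically trivial on the completion along $\infty$. So an isomorphism
$$\alpha:\mathcal E_1|_{\mathrm{FF}_S\setminus\infty}\xrightarrow{\ \sim\ }\mathcal E_b|_{\mathrm{FF}_S\setminus\infty}$$
that is meromorphic along $\infty$ gives an element $\alpha_\infty\in G(B_{\rm dR}(R))$. The set $\widetilde X(S)$ consists of those $\alpha$ such that, at every point of $S$,
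$$\alpha_\infty=g_1\,\nu(\xi)\,g_2\qquad\text{for some }g_1,g_2\in G(B^+_{\rm dR}(\Omega)).\tag{6}$$
Here $\nu$ is a representative of $\mu$ or $\mu^{-1}$, according to sign conventions; the choice plays no role. Since $\nu$ is minuscule, (6) says that $\alpha_\infty G(B_{\rm dR}^+)$ lies in the Schubert variety $\mathrm{Gr}_{\le\nu}$. This is closed in the $B^+_{\rm dR}$-affine Grassmannian [SW2, Prop. 19.2.3].

Let $\mathfrak g=\operatorname{Lie}G$. Over $\overline F$, the weights of $\nu$ give a decomposition $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, with $\dim\mathfrak g_{\pm1}=d$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak g_{-1}\oplus\mathfrak g_0$, and let $Y$ be the $F$-variety of its conjugates. The Białynicki-Birula map identifies $\mathrm{Gr}_{\le\nu}$ with $Y^\diamond$ [SW2, Prop. 19.4.2]. The resulting period map
$$\pi:X\to Y^{\rm an}$$
is étale [SW2, Prop. 23.3.3]. It sends the point (6) to $\bar g_1Q\bar g_1^{-1}$, where the bar denotes reduction modulo $\xi$.

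We will use the following observation twice:

$(*)$ *An element of $B_{\rm dR}(R)$ that lies in $B^+_{\rm dR}(\Omega)$ at every point of $S$ lies in $B^+_{\rm dR}(R)$.*

Indeed, write the element as $\xi^{-k}y$ with $y\in B^+_{\rm dR}(R)$. If $k>0$, the image of $y$ in $R$ vanishes at every point. It is then zero, because $R$ is uniform, and $k$ can be lowered.

### 4.2. Positivity

**Proposition 4.1.** *Condition (P) holds with $g=\pi$.*

*Proof.* The lowest weight of $\nu$ on $\wedge^d\mathfrak g$ is $-d$. The corresponding weight space is the line $\wedge^d\mathfrak g_{-1}$, whose stabilizer is $Q$. So sending a parabolic subgroup to the top exterior power of the Lie algebra of its unipotent radical embeds $Y$ in the projective space of lines in $\wedge^d\mathfrak g_F$. Let $A$ be the restriction of $\mathcal O(1)$. Then $L=\pi^*A^{-1}$ is a line subbundle of $\wedge^d\mathfrak g\otimes\mathcal O_X$. Its fibre at the point (6) is $\bar g_1\cdot\wedge^d\mathfrak g_{-1}$.

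On $\wedge^d\mathfrak g$, the operator $\xi^d\nu(\xi)$ is integral. Modulo $\xi$ it is the projection onto the line $\wedge^d\mathfrak g_{-1}$. By (6) and $(*)$, for $\alpha\in\widetilde X(S)$ the operator $\xi^d\alpha_\infty$ on $\wedge^d\mathfrak g$ has coefficients in $B^+_{\rm dR}(R)$. Let
$$\Theta(\alpha)\in\operatorname{End}(\wedge^d\mathfrak g)\otimes R$$
be its reduction modulo $\xi$. It is functorial in $S$.

At each point, the image of $\Theta(\alpha)$ is exactly $\bar g_1\cdot\wedge^d\mathfrak g_{-1}$, the fibre of $L$. Since $R$ is uniform, $\Theta(\alpha)$ takes values in $L$. Applying $\Theta$ to a basis of $\wedge^d\mathfrak g$ gives finitely many sections of $L$ over $\widetilde X$ with no common zero. ∎

### 4.3. Convexity

For a vector bundle $\mathcal H$ on $\mathrm{FF}_C$, let $\mathcal{BC}(\mathcal H)$ be the v-sheaf $S\mapsto H^0(\mathrm{FF}_S,\mathcal H)$ over $\operatorname{Spd}C$. We use two results of Fargues and Scholze.

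* **(B1)** The v-sheaf $\mathcal{BC}(\mathcal H)$ is separated over $\operatorname{Spd}C$ [FS, Prop. II.2.16].
* **(B2)** If all Harder–Narasimhan slopes of $\mathcal H$ are negative, then $\mathcal{BC}(\mathcal H)=0$, and $S\mapsto H^1(\mathrm{FF}_S,\mathcal H)$ is a separated v-sheaf over $\operatorname{Spd}C$ [FS, Prop. II.2.5(i) and Thm. II.2.14].

In particular, the zero sections of these sheaves are closed immersions.

Choose a closed embedding $G\subset\mathrm{SL}(V)$ over $\mathbf Q_p$, for example by adding a faithful representation to its dual. Let $q$ bound the absolute values of the weights of $\nu$ on $V$, and put
$$\mathcal H=\mathcal Hom\big(\mathcal E_1(V),\mathcal E_b(V)\big)(q\infty).$$
By (6) and $(*)$, each $\alpha\in\widetilde X(S)$ has a pole of order at most $q$ on $V$. It thus defines a section of $\mathcal H$ over $\mathrm{FF}_S$.

**Lemma 4.2.** *The map $\widetilde X\to\mathcal{BC}(\mathcal H)$ is a closed immersion.*

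*Proof.* Since $G$ is reductive, it is the pointwise stabilizer in $\mathrm{GL}(V)$ of finitely many tensors in $V$ and $V^\vee$ [De, Prop. 3.1(c)]. As a representation of $\mathrm{SL}(V)$, the dual $V^\vee$ embeds in $V^{\otimes(\dim V-1)}$. Adding the determinant tensor, we obtain finitely many $\tau_i\in V^{\otimes k_i}$ such that
$$G=\{h\in\operatorname{End}(V):h^{\otimes k_i}\tau_i=\tau_i\text{ for all }i\}$$
as schemes.

Let $\tau_{i,1}$ and $\tau_{i,b}$ be the induced sections of $\mathcal E_1(V)^{\otimes k_i}$ and $\mathcal E_b(V)^{\otimes k_i}$. A section $h$ of $\mathcal H$ comes from a meromorphic isomorphism of $G$-bundles, necessarily unique, if and only if all the sections
$$h^{\otimes k_i}\tau_{i,1}-\tau_{i,b}\in H^0\big(\mathrm{FF}_S,\mathcal E_b(V)^{\otimes k_i}(k_iq\infty)\big)$$
vanish. By (B1), this condition defines a closed subsheaf of $\mathcal{BC}(\mathcal H)$. Inside it, $\widetilde X$ is the preimage of the closed Schubert variety $\mathrm{Gr}_{\le\nu}$. ∎

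**Proposition 4.3.** *Condition (C) holds.*

*Proof.* Each $\xi_u$ defines a degree-one point $y_u$ of $\mathrm{FF}_C$, with residue field $C_u$. These points are distinct. Indeed, for $u\ne u'$ the difference $\xi_u-\xi_{u'}$ is a unit times $[p^\flat]$, so the two elements have different zeros. All these zeros lie on the circle $|p|=|[p^\flat]|$, which is disjoint from its Frobenius translates.

Choose distinct $u_1,\dots,u_k\in\overline{\mathbf F}_p^\times$, with $k\ge1$ larger than every slope of $\mathcal H$. Then $\mathcal H'=\mathcal H(-y_{u_1}-\dots-y_{u_k})$ has only negative slopes. By (B2), there is an exact sequence, functorial in $S$,
$$0\to H^0(\mathrm{FF}_S,\mathcal H)\to\bigoplus_{i=1}^k\mathcal H|_{y_{u_i}}\otimes_{C_{u_i}}R_{u_i}\to H^1(\mathrm{FF}_S,\mathcal H').$$
Choose bases of the fibres $\mathcal H|_{y_{u_i}}$, and let $t$ be the rank of $\mathcal H$. The middle term is represented by
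$$\mathbb A=(\mathbf A^t_{C_{u_1}})^\diamond\times_{\operatorname{Spd}C}\dots\times_{\operatorname{Spd}C}(\mathbf A^t_{C_{u_k}})^\diamond.$$
The last term is separated by (B2), so $\mathcal{BC}(\mathcal H)\to\mathbb A$ is a closed immersion. By Lemma 4.2, so is $\widetilde X\to\mathbb A$.

Let the $f_j$ be the $kt$ coordinates of this map. The locus in $\mathbb A$ where all coordinates have absolute value at most $\rho$ is a finite product of closed discs over $\operatorname{Spd}C$, so it is quasi-compact. Its preimage under the closed immersion $\widetilde X\to\mathbb A$ is quasi-compact as well. ∎

**Proof of Theorem A.** The space $\mathcal M_K$ is partially proper. It satisfies (P) by Proposition 4.1 and (C) by Proposition 4.3. Apply Theorem 3.1. ∎

## 5. Cohomological consequences

**Proof of Corollary B.** (1) This is Kiehl's Theorem B for Stein spaces [Ki, Satz 2.4].

(2) Colmez and Nizioł prove both conjectures, and the displayed exact sequence, for every smooth Stein variety [CN1, Rem. 1.14, Thm. 6.14 and Ch. 9]. Theorem A shows that their results apply to $X$. If $r>d$, the left term of the sequence is zero. The right term is zero too: $H^r_{\rm dR}(X_C)=0$ by Theorem B, and so $H^r_{\rm HK}(X_C)=0$ by the Hyodo–Kato isomorphism.

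(3) Let $(U_m)$ be an affinoid exhaustion of $X$. Artin vanishing for affinoids [BM, Thm. 7.3] gives $H^i(U_{m,C},\mathbf Z/\ell^n)=0$ for $i>d$. By Poincaré duality [Hu, §7.5], $H^i_c(U_{m,C},\mathbf Z/\ell^n)=0$ for $i<d$. We have
$$R\Gamma_c(X_C,\mathbf Z/\ell^n)=\varinjlim_mR\Gamma_c(U_{m,C},\mathbf Z/\ell^n)$$
and, with the usual definition [FS, §IX.3],
$$R\Gamma_c(X_C,\mathbf Z_\ell)=\varinjlim_m\,R\varprojlim_nR\Gamma_c(U_{m,C},\mathbf Z/\ell^n).$$
Both complexes are therefore concentrated in degrees at least $d$. Finally, the $\ell$-torsion in $H^d_c(X_C,\mathbf Z_\ell)$ is a quotient of $H_c^{d-1}(X_C,\mathbf Z/\ell)=0$. ∎

Two further statements were deduced from the Hansen–Scholze conjecture by other authors. Theorem A makes them unconditional; the deductions are theirs and are not repeated here.

* Let $b$ be basic, and let $\rho$ be a supercuspidal representation of $G_b(\mathbf Q_p)$ whose Fargues–Scholze parameter is supercuspidal. Then the $\rho$-part of the $\ell$-adic cohomology of the tower is concentrated in the middle degree. Hansen proved this when the tower uniformizes the basic locus of a global Shimura variety [Ha, Thm. 1.1], and explained that the Stein property removes that hypothesis [Ha, §1.3].
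* For $b$ basic and $\mu$ minuscule, the lower bound holds in the cohomological range conjectured by Koshikawa and Shin for local shtuka spaces [KS, Rem. 6.3.2].
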